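\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\NN}{\mathcal N}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\bf Shifted Berezin--Li--Yau inequality and P\'olya inequality in hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Berezin--Li--Yau inequality holds on every open set of finite volume in the hyperbolic space $\HH^n$, with the Euclidean constant and with the whole spectral gap $(n-1)^2/4$ subtracted. This settles a conjecture of Laptev from 2023, which was open for $n\ge4$. The result extends to all rank one symmetric spaces of noncompact type. We also prove Laptev's shifted P\'olya conjecture for all convex domains in $\HH^2$, and for all open sets in $\HH^n$ near the bottom of the spectrum.
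\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega$ be an open set of finite volume $|\Omega|$ in $\R^n$ or in the hyperbolic space $\HH^n$ of curvature $-1$, $n\ge2$. Its Dirichlet eigenvalues are $0<\lambda_1\le\lambda_2\le\cdots$. We put
$$\NN_\Omega(\lambda)=\#\{k:\lambda_k<\lambda\},\qquad R_\Omega(\lambda)=\sum_k(\lambda-\lambda_k)_+,$$
and write $\omega(n)$ for the volume of the Euclidean unit ball.

For $\Omega\subset\R^n$, P\'olya \cite{P54} conjectured that
\begin{equation}\label{polya}
\NN_\Omega(\lambda)\le\frac{\omega(n)|\Omega|}{(2\pi)^n}\lambda^{n/2}.
\end{equation}
He verified this for tiling domains \cite{P61}. Balls were treated by Filonov, Levitin, Polterovich and Sher \cite{FLPS}, and simply connected planar domains very recently by Tang and Wang \cite{TW}. On arbitrary sets, Berezin \cite{B} and Li and Yau \cite{LY} proved the integrated form
\begin{equation}\label{bly}
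R_\Omega(\lambda)\le\frac2{n+2}\frac{\omega(n)|\Omega|}{(2\pi)^n}\lambda^{1+n/2}.
\end{equation}
Melas \cite{M}, and later Gan, Jiang and Lin \cite{GJL}, sharpened \eqref{bly} by a correction which amounts to shifting $\lambda$. That shift is governed by the moment of inertia, and it disappears on large domains.

In $\HH^n$ the geometry suggests a shift that does not depend on the domain, since the spectrum of the whole space begins at $\rho^2$, where $\rho=(n-1)/2$. In a lecture in 2023, Laptev conjectured that for every $\Omega\subset\HH^n$ of finite volume and every $s>0$,
\begin{align}
\NN_\Omega(\rho^2+s^2)&\le\frac{\omega(n)|\Omega|}{(2\pi)^n}s^{n},\label{L1}\\
R_\Omega(\rho^2+s^2)&\le\frac2{n+2}\frac{\omega(n)|\Omega|}{(2\pi)^n}s^{n+2};\label{L2}
\end{align}
see \cite[Conjectures 1 and 2]{DZ}.

Ilyin, Laptev and Weinmann \cite{ILW} obtained both bounds with larger constants. For $n=3$, \eqref{L2} follows from the work of Strichartz \cite{S}. Dai and Zhao \cite{DZ} recently proved \eqref{L1} for geodesic balls. For general sets they proved \eqref{L2} when $n=2,3$, and for $n\ge4$ they obtained it with the smaller shift $n(n-1)/6$ in place of $\rho^2$.

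The method of Berezin and of Li and Yau cannot reach \eqref{L2} for $n\ge4$. It compares $R_\Omega/|\Omega|$ with the Plancherel measure of the whole space, and that measure is too large. In $\HH^5$, for instance, its density is $p^2(p^2+1)$ where the Euclidean one is $p^4$. A proof has to gain something from the boundary of an arbitrary open set.

Our main result is \eqref{L2} in every dimension. The proof also covers the Damek--Ricci spaces \cite{DR}, a class that contains the complex and quaternionic hyperbolic spaces and the Cayley hyperbolic plane.

\begin{thm}\label{main}
Let $X$ be $\HH^n$, $n\ge2$, or a Damek--Ricci space of dimension $n$. Let $\rho^2$ be the bottom of the spectrum of $X$. Then \eqref{L2} holds for every open set $\Omega\subset X$ of finite volume and every $s>0$.
\end{thm}

Theorem \ref{main} comes from a sharper bound, Theorem \ref{sharper} below. The constant in \eqref{L2} is optimal by Weyl's law. The shift is optimal because $\lambda_1\to\rho^2$ on large balls. In terms of eigenvalues we have the following.

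\begin{cor}\label{sums}
Under the assumptions of Theorem \ref{main}, for all $k\ge1$ and $s>0$,
$$\frac1k\sum_{i=1}^k\lambda_i\ge\rho^2+\frac n{n+2}(2\pi)^2\Big(\frac k{\omega(n)|\Omega|}\Big)^{2/n},$$
$$\NN_\Omega(\rho^2+s^2)\le\Big(1+\frac2n\Big)^{n/2}\frac{\omega(n)|\Omega|}{(2\pi)^n}s^n.$$
\end{cor}

We do not prove \eqref{L1} in full. Applied to small domains it would give \eqref{polya} for all Euclidean domains, and that problem is not settled here. We prove \eqref{L1} in two situations. The first is at low energy, for arbitrary sets.

\begin{cor}\label{low}
For every open $\Omega\subset\HH^n$ of finite volume and $0<s\le1/3$,
$$\NN_\Omega(\rho^2+s^2)\le C(n)\,s^{-3}e^{-(n-1)\pi/s}\,|\Omega|.$$
In particular there is $s(n)>0$ such that \eqref{L1} holds for all such $\Omega$ and all $s\le s(n)$.
\end{cor}

The second is at all energies, in the plane.

\begin{thm}\label{convex}
Let $\Omega\subset\HH^2$ be an open set of finite area. Suppose there is a point at infinity such that each geodesic ending at that point meets $\Omega$ in a connected or empty set. Then
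$$\lambda_k\ge\frac14+\frac{4\pi k}{|\Omega|}\qquad\text{for all }k\ge1.$$
In particular, \eqref{L1} holds for every convex domain in $\HH^2$.
\end{thm}

As in \cite{ILW}, we work in horospherical coordinates. Berezin's argument uses the majorant $(\lambda+\Delta)_+$ of $\lambda+\Delta$, but any nonnegative majorant would do. Among the majorants that commute with horospherical translations and dilations, the positive part is not the cheapest, because that group is not unimodular. The cost of the cheapest one is a sum of eigenvalues of a one-dimensional problem. By scaling, this sum is also a moment of order $(n-1)/2$ of a second problem. A trace inequality of Lieb and Thirring then reduces it to the Plancherel formula of $\HH^3$, which is exactly Euclidean.

Section 2 carries this out and contains the proofs of Theorem \ref{main} and the two corollaries. Section 3 is independent of it and contains the proof of Theorem \ref{convex}.

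\section{Shifted Berezin--Li--Yau inequality}

We first fix coordinates; see \cite{ADY}. Up to a constant factor in the metric, which does not affect \eqref{L2}, the space $X$ is $\R_t\times\R^m_x\times\R^q_z$ with the orthonormal frame
$$\partial_t,\qquad e^{t/2}X_i,\qquad e^t\partial_{z_l},\qquad\text{where }X_i=\partial_{x_i}+\tfrac12\sum_l(J_lx)_i\,\partial_{z_l}.$$
Here $q\ge1$, $m$ is even, and the $J_l$ are skew-symmetric matrices with $(\sum_l\zeta_lJ_l)^2=-|\zeta|^2$. Real hyperbolic space is the case $m=0$, in which everything involving $x$ is to be omitted. We set
$$\nu=m+q=n-1,\qquad 2\rho=\frac m2+q.$$
The volume element is $e^{-2\rho t}\,dt\,dx\,dz$, and the bottom of the spectrum is $\rho^2$.

For $u\in C_c^\infty(X)$ write $u=e^{\rho t}v$. The norm of $u$ in $L^2(X)$ equals the norm of $v$ in $L^2(dt\,dx\,dz)$, and
\begin{equation}\label{form}
\int_X\big(|\nabla u|^2-\rho^2|u|^2\big)=\int\Big(|\partial_tv|^2+e^t\sum_i|X_iv|^2+e^{2t}|\nabla_zv|^2\Big)dt\,dx\,dz.
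\end{equation}

Fix $s>0$. For a continuous function $V\ge0$ on $\R$ put
$$\mathfrak q_V[v]=\int_\R\big(|v'|^2+(V-s^2)|v|^2\big)dt.$$
Let $\nn(V)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\R)$ on which $\mathfrak q_V$ is negative definite. This number does not change when $V$ is translated. For $a\ge0$ define
$$U_a(t)=ae^t+e^{2t},\qquad g(a)=\int_0^\infty\nn\big(U_a+Ee^{-2\rho t}\big)\,dE.$$

\begin{lem}\label{majorant}
For each $a\ge0$ there are functions $f_{a,1},f_{a,2},\ldots\in L^2_{\rm loc}(\R)$ such that
$$-\mathfrak q_{U_a}[v]\le\sum_r\Big|\int_\R v\overline{f_{a,r}}\,dt\Big|^2\quad\big(v\in C_c^\infty(\R)\big),\qquad\sum_r\int_\R e^{2\rho t}|f_{a,r}|^2dt=g(a).$$
Moreover,
\begin{equation}\label{gsup}
g(a)=\sup\Big(-\sum_i\mathfrak q_{U_a}[v_i]\Big),
\end{equation}
where the supremum is over the finite families in $C_c^\infty(\R)$ that are orthonormal in $L^2(e^{-2\rho t}dt)$. In particular, $g$ is convex.
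\end{lem}

\begin{proof}
The operator $e^{2\rho t}(-\partial_t^2+U_a-s^2)$ on $C_c^\infty(\R)$ is symmetric in $L^2(e^{-2\rho t}dt)$, and its form is $\mathfrak q_{U_a}$. It is bounded below, because $e^{2\rho t}(s^2-U_a)_+$ is bounded. Let $A$ be its Friedrichs extension.

By the variational principle, the spectral subspace of $A$ below $-E$ has dimension $\nn(U_a+Ee^{-2\rho t})$. This is finite for $E>0$, since the potential tends to $+\infty$ in both directions. So the negative spectrum of $A$ consists of eigenvalues $-E_r$, and $\sum_rE_r=g(a)$. Formula \eqref{gsup} is the variational principle for this sum.

Let $\phi_r$ be the corresponding orthonormal eigenfunctions. The spectral theorem gives
$$-\mathfrak q_{U_a}[v]\le\sum_rE_r\Big|\int v\overline{\phi_r}\,e^{-2\rho t}dt\Big|^2,$$
and we take $f_{a,r}=\sqrt{E_r}\,e^{-2\rho t}\phi_r$.
\end{proof}

Next we introduce the self-adjoint operator $h=-\partial_t^2+e^{-2\rho t}$ on $L^2(\R)$. We write $(s^2-h)_+^\gamma(t,t)$ for the diagonal of the kernel of $(s^2-h)_+^\gamma$.

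\begin{lem}\label{exact}
For $\gamma>0$,
$$\int_\R e^{-2\rho t}(s^2-h)_+^\gamma(t,t)\,dt=\frac1{\pi\rho}\int_0^s(s^2-p^2)^\gamma p^2\,dp.$$
\end{lem}

\begin{proof}
The operator $h_0=-\partial_\sigma^2+e^{2\sigma}$ is diagonalized by the Kontorovich--Lebedev transform \cite{Leb}. For bounded $\varphi$ with bounded support,
\begin{equation}\label{KL}
\varphi(h_0)(\sigma,\sigma)=\frac2{\pi^2}\int_0^\infty\varphi(p^2)\,p\sinh(\pi p)\,K_{ip}(e^\sigma)^2\,dp.
\end{equation}
By \cite[6.576.4]{GR},
\begin{equation}\label{K2}
\int_0^\infty rK_{ip}(r)^2dr=\frac{\pi p}{2\sinh\pi p},\qquad\int_0^\infty K_{ip}(r)^2dr=\frac{\pi^2}{4\cosh\pi p}.
\end{equation}
The first formula in \eqref{K2} gives
$$\int_\R e^{2\sigma}\varphi(h_0)(\sigma,\sigma)\,d\sigma=\frac1\pi\int_0^\infty\varphi(p^2)p^2\,dp.$$
The substitution $\rho e^\sigma=e^{-\rho t}$ turns $h$ into $\rho^2h_0$ and $e^{-2\rho t}$ into $\rho^2e^{2\sigma}$. The lemma follows with $\varphi(E)=(s^2-\rho^2E)_+^\gamma$.
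\end{proof}

We shall use the following inequality of Lieb and Thirring \cite{LT}; see also Araki \cite{A}. For bounded nonnegative operators $F,T$ and $\gamma\ge1$,
\begin{equation}\label{ALT}
\Tr(TFT)^\gamma\le\Tr(T^\gamma F^\gamma T^\gamma).
\end{equation}

\begin{lem}\label{moment}
Let $W>0$ be continuous on $\R$ and let $\gamma\ge1$. Then
$$\int_0^\infty\nn\big(\alpha W+e^{-2\rho t}\big)\,d(\alpha^\gamma)\le\int_\R W(t)^{-\gamma}(s^2-h)_+^\gamma(t,t)\,dt.$$
\end{lem}

\begin{proof}
Put $F=(s^2-h)_+$, and let $T_M$ be multiplication by $1_{[-M,M]}W^{-1/2}$. The operator $T_MFT_M$ is compact, because $F$ has a continuous kernel. Let $N_M(\alpha)$ be the number of its eigenvalues above $\alpha$. This number is nondecreasing in $M$.

Suppose that $\mathfrak q_{\alpha W+e^{-2\rho t}}$ is negative definite on a finite-dimensional space $\mathcal L\subset C_c^\infty(\R)$. Since $F\ge s^2-h$, every nonzero $v\in\mathcal L$ satisfies $\langle Fv,v\rangle>\alpha\|W^{1/2}v\|^2$. For large $M$ we have $v=T_M(W^{1/2}v)$ on $\mathcal L$, so $\dim\mathcal L\le N_M(\alpha)$.

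Hence $\nn(\alpha W+e^{-2\rho t})\le\lim_MN_M(\alpha)$. By monotone convergence, the left side in the lemma is at most $\sup_M\Tr(T_MFT_M)^\gamma$. Now apply \eqref{ALT}.
\end{proof}

\begin{thm}\label{sharper}
For every open $\Omega\subset X$ of finite volume,
$$R_\Omega(\rho^2+s^2)\le D(s)|\Omega|,\qquad\text{where }D(s)=\frac{q\,\omega(q)}{(2\pi)^\nu}\int_{\R^m}g(|\xi|^2)\,d\xi.$$
When $m=0$, the integral is understood as $g(0)$.
\end{thm}

\begin{proof}
Let $v_1,\dots,v_N\in C_c^\infty(\Omega)$ be orthonormal in $L^2(dt\,dx\,dz)$. By \eqref{form} and the variational principle, it suffices to show that
$$S:=\sum_j\int\Big(s^2|v_j|^2-|\partial_tv_j|^2-e^t\sum_i|X_iv_j|^2-e^{2t}|\nabla_zv_j|^2\Big)dt\,dx\,dz\le D(s)|\Omega|.$$

Take the Fourier transform in $z$. For $\zeta\ne0$, the operator $-\sum_iX_i^2$ becomes a sum of $m/2$ planar Landau Hamiltonians with field strength $|\zeta|$. Thus $L^2(\R^m)$ splits into eigenspaces indexed by $k\in\mathbb N_0^{m/2}$, with eigenvalues $|\zeta|a_k$, where $a_k=\sum_l(2k_l+1)$. An orthonormal basis $(\psi_{k,\mu})_\mu$ of the $k$-th eigenspace satisfies
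$$\sum_\mu|\psi_{k,\mu}(x)|^2=\Big(\frac{|\zeta|}{2\pi}\Big)^{m/2}.$$
For $m=0$ there is a single term, with $a_k=0$ and $\psi=1$.

Define $c_{j,k,\mu}(t)=\int v_je^{-i\zeta\cdot z}\overline{\psi_{k,\mu}}\,dx\,dz$, which belongs to $C_c^\infty(\R)$. Since $|\zeta|a_ke^t+|\zeta|^2e^{2t}=U_{a_k}(t+\log|\zeta|)$, Plancherel's theorem gives
$$S=-\int_{\R^q}\sum_{j,k,\mu}\mathfrak q_{U_{a_k}(\cdot+\log|\zeta|)}[c_{j,k,\mu}]\,\frac{d\zeta}{(2\pi)^q}.$$
We apply Lemma \ref{majorant}, translated by $\log|\zeta|$. We then sum over $j$ by Bessel's inequality in $L^2(\Omega,dt\,dx\,dz)$, applied to the functions
$$f_{a_k,r}(t+\log|\zeta|)\,\psi_{k,\mu}(x)\,e^{i\zeta\cdot z}.$$
After summing over $\mu$ we obtain
$$S\le(2\pi)^{-q-m/2}\int_\Omega\sum_{k,r}\int_{\R^q}|\zeta|^{m/2}\,\big|f_{a_k,r}(t+\log|\zeta|)\big|^2\,d\zeta\;dt\,dx\,dz.$$
Because $m/2+q=2\rho$, the integral in $\zeta$ equals
$$q\,\omega(q)\,e^{-2\rho t}\int_\R e^{2\rho\tau}|f_{a_k,r}(\tau)|^2\,d\tau.$$
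The factor $e^{-2\rho t}$ is the volume density. Therefore
$$S\le(2\pi)^{-q-m/2}\,q\,\omega(q)\,|\Omega|\sum_kg(a_k).$$

This finishes the proof if $m=0$. For $m>0$ we use convexity as in \cite{ELV}. The number $a_k$ is the mean of $2\sum_l\kappa_l$ over the cube $k+[0,1]^{m/2}$. Jensen's inequality gives
$$\sum_kg(a_k)\le\int_{\R_+^{m/2}}g\Big(2\sum_l\kappa_l\Big)d\kappa=(2\pi)^{-m/2}\int_{\R^m}g(|\xi|^2)\,d\xi.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the definition of $g$,
$$D(s)=\frac{q\,\omega(q)}{(2\pi)^\nu}\int_{\R^m}\int_0^\infty\nn\big(|\xi|^2e^t+e^{2t}+Ee^{-2\rho t}\big)\,dE\,d\xi.$$
Put $E=r^{2\rho}$, translate $t$ by $\log r$, and replace $\xi$ by $\xi/\sqrt r$. The potential becomes $|\xi|^2e^t+r^2e^{2t}+e^{-2\rho t}$, and $dE\,d\xi$ becomes $2\rho r^{q-1}dr\,d\xi$. Hence
\begin{equation}\label{dual}
D(s)=\frac{2\rho}{(2\pi)^\nu}\int_{\R^m\times\R^q}\nn\big(|\xi|^2e^t+|\zeta|^2e^{2t}+e^{-2\rho t}\big)\,d\xi\,d\zeta.
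\end{equation}

Suppose first that $n\ge3$, so that $\gamma=\nu/2\ge1$. Write $(\xi,\zeta)=\sqrt\alpha\,\theta$ with $\theta=(\theta',\theta'')\in\mathbb S^{\nu-1}$, and put $W_\theta(t)=|\theta'|^2e^t+|\theta''|^2e^{2t}$. Then $d\xi\,d\zeta=\nu^{-1}d(\alpha^{\nu/2})\,d\theta$. Lemma \ref{moment}, applied for each $\theta$, yields
$$D(s)\le\frac{2\rho}{(2\pi)^\nu}\int_\R(s^2-h)_+^{\nu/2}(t,t)\Big(\frac1\nu\int_{\mathbb S^{\nu-1}}W_\theta(t)^{-\nu/2}d\theta\Big)dt.$$
The expression in large parentheses is the volume of the ellipsoid $\{|\xi|^2e^t+|\zeta|^2e^{2t}<1\}$, namely $\omega(\nu)e^{-2\rho t}$. This is exactly the weight in Lemma \ref{exact}, and so
$$D(s)\le\frac{4\,\omega(\nu)}{(2\pi)^{n}}\int_0^s(s^2-p^2)^{\nu/2}p^2\,dp.$$
On the other hand, integrating first in $\nu$ variables and then by parts,
$$\int_{\R^n}(s^2-|\eta|^2)_+\,d\eta=\frac{2\omega(\nu)}{\nu+2}\int_{-s}^s(s^2-p^2)^{1+\nu/2}dp=4\,\omega(\nu)\int_0^s(s^2-p^2)^{\nu/2}p^2\,dp.$$
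The left side equals $\frac2{n+2}\omega(n)s^{n+2}$. Together with Theorem \ref{sharper}, this proves \eqref{L2}.

It remains to treat the known case $n=2$, where $m=0$, $q=1$ and $2\rho=1$. By \eqref{gsup}, \eqref{KL} and the second formula in \eqref{K2},
$$g(0)\le\int_\R e^\sigma(s^2-h_0)_+(\sigma,\sigma)\,d\sigma=\frac12\int_0^s(s^2-p^2)\,p\tanh(\pi p)\,dp\le\frac{s^4}8.$$
Thus $D(s)=g(0)/\pi\le s^4/(8\pi)$, which is the required bound.
\end{proof}

\begin{rem}\rm
The usual argument corresponds to replacing $\sum_rf_{a,r}\otimes f_{a,r}$ by the positive part of $s^2+\partial_t^2-U_a$ in the unweighted space $L^2(\R)$. That choice returns the Plancherel measure of $X$. Integration in $\zeta$, however, charges a majorant with the weight $e^{2\rho t}$. Lemma \ref{majorant} takes the positive part after this weight has been inserted.
\end{rem}

\begin{proof}[Proof of Corollary \ref{sums}]
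For the first inequality, use $k\lambda-\sum_{i\le k}\lambda_i\le R_\Omega(\lambda)$ with $\lambda=\rho^2+(2\pi)^2\big(k/(\omega(n)|\Omega|)\big)^{2/n}$. For the second, use
\begin{equation}\label{count}
\NN_\Omega(\rho^2+s^2)\le\frac{R_\Omega(\rho^2+\sigma^2)}{\sigma^2-s^2}\qquad(\sigma>s)
\end{equation}
with $\sigma^2=(1+2/n)s^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{low}]
Here $m=0$. Let $s\le1/2$. If $E\ge1$, the potential $V=e^{2t}+Ee^{-2\rho t}$ is at least $1$ everywhere, and $\nn(V)=0$.

If $E<1$, then $V\ge1$ outside an interval of length $L=(2\rho)^{-1}\log(1/E)$. The eigenvalues $p_k^2$ of the square well of depth $1$ and length $L$ solve $p_kL+2\arcsin p_k=k\pi$. So $\nn(V)\ge k$ forces $s(L+\pi)>k\pi$, that is, $E<e^{-2\pi\rho(k/s-1)}$.

Summing over $k$ gives $D(s)\le C(n)e^{-(n-1)\pi/s}$ for $s\le1/2$. For $s\le1/3$ we combine this with Theorem \ref{sharper} and \eqref{count}, taking $\sigma=s/(1-s)$. Then $\sigma\le1/2$, $1/\sigma=1/s-1$ and $\sigma^2-s^2\ge2s^3$, which gives the claim.
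\end{proof}

\section{Shifted P\'olya inequality}

This section is devoted to Theorem \ref{convex}. We first bound the energy on each geodesic from below by minus the square of a positive integral operator. We then count eigenvalues in the transversal variable. The idea of counting by the total phase of a unitary transport, with a trace that measures area, is due to Tang and Wang \cite{TW}. The transport used here is a different one, and we count by the triangular structure of a dissipative Volterra operator, in the spirit of \cite{GK}. Inner products are linear in the first variable.

\begin{lem}\label{slice}
For every $s>0$ there is a continuous positive definite function $\beta$ on $\R$, with $\beta(0)=s^2/4$, such that for every open interval $I$ and every $\chi\in C_c^\infty(I)$,
$$\int_I\big(|\chi'|^2-s^2|\chi|^2\big)dt\ge-\int_I\Big|\int_Ie^{-(t-t')/2}\beta(t-t')\chi(t')\,dt'\Big|^2dt.$$
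\end{lem}

\begin{proof}
For $\im p\ge0$ define
$$\ell(p)=i\int_0^\infty e^{ipt}\frac{\sin st}{t\cosh(t/2)}\,dt.$$
This function is analytic in the upper half-plane and continuous up to the real axis. An integration by parts shows that it is $O((1+|p|)^{-1})$. For real $p$,
$$\im\ell(p)=\frac\pi2\int_{-s}^s\frac{d\sigma}{\cosh\pi(p-\sigma)}\in\Big(0,\frac\pi2\Big).$$
By the maximum principle, $0\le\im\ell\le\pi/2$ in the whole half-plane. Therefore
$$w(p)=-s\tanh\big(\ell(p)/2\big)$$
is bounded and analytic there, and $\im w\le0$.

The function $w+s\ell/2$ is $O((1+|p|)^{-3})$. So it is the Fourier transform of a bounded continuous function that vanishes for $t\le0$. It follows that
$$w(p)=\int_0^\infty\kappa(t)e^{ipt}dt,$$
where $\kappa\in L^2$ is bounded and continuous on $[0,\infty)$, and $\kappa(0)=-is^2/2$. Extend $\kappa$ by zero to $t<0$, and put
$$\beta(t)=\tfrac i2\big(\kappa(t)-\overline{\kappa(-t)}\big)\quad(t\ne0),\qquad\beta(0)=s^2/4.$$
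Then $\beta$ is continuous. Its Fourier transform is $-\im w\ge0$, so $\beta$ is positive definite.

For $\im p>1/2$ we have
$$\ell(p+\tfrac i2)+\ell(p-\tfrac i2)=2i\int_0^\infty e^{ipt}\frac{\sin st}t\,dt=\log\frac{p-s}{p+s}.$$
The hyperbolic tangent of half the right side is $-s/p$. With $w_\pm=w(p\pm i/2)$, the addition formula for $\tanh$ gives
\begin{equation}\label{functional}
w_+w_--p(w_++w_-)+s^2=0.
\end{equation}
Let $V_\pm$ be convolution with $e^{\mp t/2}\kappa(t)$, and let $P=i\partial_t$. Under the transform $\chi\mapsto\int\chi e^{ipt}dt$, these operators become multiplication by $w_\pm$ and $p$. Hence \eqref{functional} says that
$$V_-V_+\chi-PV_+\chi-V_-P\chi+s^2\chi=0.$$
Pairing this identity with $\chi$, we find
$$\int_\R\big(|\chi'|^2-s^2|\chi|^2\big)dt=\int_\R(V_+\chi-P\chi)\,\overline{(V_-^*\chi-P\chi)}\,dt.$$
The first factor on the right vanishes to the left of $I$, and the second vanishes to the right of $I$. So we may integrate over $I$ only. Finally, $\re(a\bar b)\ge-|a-b|^2/4$, and $\frac i2(V_+-V_-^*)$ has the kernel $e^{-(t-t')/2}\beta(t-t')$.
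\end{proof}

Let $T$ be an invertible matrix with $\im T:=(T-T^*)/2i\ge0$. Its eigenvalues have arguments in $[0,\pi]$. We denote the sum of these arguments, counted with algebraic multiplicity, by $\Phi(T)$. It depends continuously on $T$.

\begin{lem}\label{matrix}
If $\langle Ty,y\rangle$ is real and negative for all nonzero $y$ in a subspace $\mathcal M$, then $\pi\dim\mathcal M\le\Phi(T)$.
\end{lem}

\begin{proof}
The nonnegative matrix $\im T$ annihilates $\mathcal M$. Thus, with respect to $\mathcal M\oplus\mathcal M^\perp$,
$$T=\begin{pmatrix}A&C\\C^*&T'\end{pmatrix},\qquad A=A^*<0.$$
For $0\le\tau\le1$ put
$$S_\tau=\begin{pmatrix}1&-\tau A^{-1}C\\0&1\end{pmatrix},\qquad T_\tau=S_\tau^*TS_\tau.$$
Then $\im T_\tau\ge0$ and $\det T_\tau=\det T$. So $\Phi(T_\tau)$ is continuous in $\tau$ and constant modulo $2\pi$, and hence constant. Since $T_1=A\oplus(T'-C^*A^{-1}C)$, we have $\Phi(T_1)\ge\pi\dim\mathcal M$.
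\end{proof}

\begin{lem}\label{counting}
Let $J$ be a bounded interval, and let $B\ge0$ be an integral operator on $L^2(J)$ whose kernel is continuous on $\overline J\times\overline J$. Let $G\subset\R_x\times J$ be open and bounded. Suppose that
$$\mathfrak b[f]=\int_G\big(|\partial_xf|^2-|Bf|^2\big)\,dx\,dt$$
is negative definite on a finite-dimensional space $\mathcal L\subset C_c^\infty(G)$, where $B$ acts in the variable $t$. Then
$$\dim\mathcal L\le\frac1\pi\int_GB(t,t)\,dx\,dt.$$
\end{lem}

\begin{proof}
Let $\Pi(x)$ be multiplication by the indicator function of the slice $\{t:(x,t)\in G\}$. Let $U(x)$ be the unitary solution of
$$U'=iB^{1/2}\Pi B^{1/2}U,\qquad U(0)=1,$$
and put $\Gamma(x)=U(x)^{-1}B^{1/2}\Pi(x)$. By Mercer's theorem,
\begin{equation}\label{trace}
\int_\R\|\Gamma(x)\|_{HS}^2\,dx=\int_GB(t,t)\,dx\,dt.
\end{equation}

For $y,\tilde y\in L^2(G)$ define
$$\mathfrak t(y,\tilde y)=\langle y,\tilde y\rangle+2i\iint_{x<x'}\big\langle\Gamma(x)y(x),\Gamma(x')\tilde y(x')\big\rangle\,dx\,dx'.$$
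Writing $Z=\Gamma y$, we have
\begin{equation}\label{parts}
\begin{aligned}
\re\mathfrak t(y,y)&=\|y\|^2+2\im\iint_{x'<x}\langle Z(x),Z(x')\rangle\,dx'\,dx,\\
\im\mathfrak t(y,y)&=\Big\|\int_\R Z\,dx\Big\|^2.
\end{aligned}
\end{equation}

For $f\in C_c^\infty(G)$ take $y=\partial_xf-i\Pi Bf\in L^2(G)$. Direct differentiation gives $(U^{-1}B^{1/2}f)'=Z$. Since $f$ has compact support,
$$U(x)^{-1}B^{1/2}f(x)=\int_{-\infty}^xZ\,dx',\qquad\int_\R Z\,dx=0.$$
Expanding $|\partial_xf|^2=|y+i\Pi Bf|^2$ and using \eqref{parts}, we get
$$\mathfrak b[f]=\|y\|^2+2\im\int_\R\langle B^{1/2}y,B^{1/2}f\rangle\,dx=\mathfrak t(y,y).$$
Thus $f\mapsto y$ maps $\mathcal L$ injectively onto a space $\mathcal M$ on which $\mathfrak t$ is real and negative.

Fix $0<\epsilon\le1/4$. Divide the $x$-axis into finitely many intervals $I_j$ such that $\tau_j=\int_{I_j}\|\Gamma\|_{HS}^2\,dx\le\epsilon$. Let $H_j$ be the space of restrictions of the functions in $\mathcal M$ to $\{x\in I_j\}$. Let $T$ represent $\mathfrak t$ on the finite-dimensional space $\bigoplus_jH_j$, which contains $\mathcal M$.

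By \eqref{parts}, $\im T\ge0$. Moreover, $T$ is block triangular with diagonal blocks $1+Y_j$, and
$$\|Y_j\|_{HS}\le2\tau_j,\qquad\im\Tr Y_j\le\tau_j.$$
The first bound follows from the kernel of $\mathfrak t$. The second follows from \eqref{parts}, because the map $y\mapsto\int_{I_j}\Gamma y\,dx$ has squared Hilbert--Schmidt norm $\tau_j$.

The eigenvalues $z$ of $Y_j$ satisfy $|z|\le1/2$. Hence $T$ is invertible, and $\arg(1+z)\le\im z+|z|^2$. By Schur's inequality, $\sum|z|^2\le\|Y_j\|_{HS}^2$. Lemma \ref{matrix} now gives
$$\pi\dim\mathcal L\le\Phi(T)\le\sum_j(\tau_j+4\tau_j^2)\le(1+4\epsilon)\sum_j\tau_j.$$
We conclude by \eqref{trace}, letting $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Use coordinates $(x,t)$ with the metric $dt^2+e^{-2t}dx^2$, placing the given point at $t=+\infty$. Then every slice $\{t:(x,t)\in\Omega\}$ is an interval or empty.

Let $N=\NN_\Omega(\frac14+s^2)$. There is an $N$-dimensional subspace of $C_c^\infty(\Omega)$ on which
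$$Q[u]=\int_\Omega\Big(|\nabla u|^2-\big(\tfrac14+s^2\big)|u|^2\Big)$$
is negative definite. Choose a bounded open rectangle $J'\times J$ that contains the supports of these functions, and put $G=\Omega\cap(J'\times J)$. The slices of $G$ are still intervals or empty.

Write $u=e^{t/2}\chi$ and $f=e^t\chi$. As in \eqref{form},
$$Q[u]=\int_G\big(|\partial_xf|^2+|\partial_t\chi|^2-s^2|\chi|^2\big)\,dx\,dt.$$
Let $B$ be the nonnegative operator on $L^2(J)$ with kernel $e^{-t/2}\beta(t-t')e^{-t'/2}$. Lemma \ref{slice}, applied on each slice, shows that $Q[u]\ge\mathfrak b[f]$. By Lemma \ref{counting},
$$N\le\frac1\pi\int_G\frac{s^2}4\,e^{-t}\,dx\,dt\le\frac{s^2|\Omega|}{4\pi}.$$
Letting $\frac14+s^2$ decrease to $\lambda_k$ gives $4\pi k\le(\lambda_k-\frac14)|\Omega|$.
\end{proof}

\end{document}
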